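\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\fq}{\mathbb F_q}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\KK}{\mathbb K}
\newcommand{\RR}{\mathcal R}
\newcommand{\fs}{\mathfrak S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\mm}{\mathbf m}
\newcommand{\vv}{\mathbf v}

\begin{document}

\title[Chowla and quadratic Bateman--Horn in characteristic 2]
{The polynomial Chowla conjecture and the quadratic Bateman--Horn
conjecture over every finite field of characteristic 2}
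\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every even $q$, including $q=2$, we prove that the M\"obius function
cancels on the values of any separable polynomial over $\fq[T]$, and we
prove the Bateman--Horn conjecture for irreducible separable quadratics
over $\fq[T]$. Both results hold with a power saving.
\end{abstract}
\maketitle

\section{Introduction}

Let $A=\fq[T]$ and $K=\fq(T)$. We write $A_n$ for the set of polynomials
of degree less than $n$, and $M_n$ for the set of monic polynomials of
degree $n$. A prime is a monic irreducible polynomial $P$, and
$|P|=q^{\deg P}$. The M\"obius function $\mu(G)$ equals $(-1)^r$ when $G$
is a non-zero constant times a product of $r$ distinct primes, and
vanishes otherwise.

Let $F\in A[X]$ be non-constant and separable, that is, without repeated
roots in an algebraic closure of $K$. The polynomial form of Chowla's
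conjecture asserts that
\begin{equation}\label{chowla}
 \sum_{f\in A_n}\mu(F(f))=o(q^n),\qquad n\to\infty .
\end{equation}
If $F$ is also irreducible, the Bateman--Horn conjecture asserts that
$F(f)$ is irreducible with frequency $\fs(F)/\deg F(f)$. Here
\begin{equation}\label{singular}
 \fs(F)=\prod_P\frac{1-\rho(P)/|P|}{1-1/|P|},
\end{equation}
the primes are ordered by degree, and $\rho(d)$ is the number of roots of
$F$ modulo $d$. Conrad, Conrad and Gross \cite{CCG} showed that both
statements can fail for inseparable $F$.

When $n$ is fixed and $q\to\infty$, Chowla's conjecture for products of
shifts was proved by Carmon and Rudnick \cite{CR} for odd $q$ and by
Carmon \cite{Carmon} for even $q$, and the Bateman--Horn conjecture was
treated by Entin \cite{Entin}. For fixed $q$, the main results are those
of Sawin and Shusterman, who require $q$ to be a large power of an odd
prime $p$. They proved Chowla's conjecture for shifts and the twin prime
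conjecture in \cite{SS1}, where they also asked about characteristic 2.
In \cite{SS2} they proved \eqref{chowla} in degree $k$ when
$q>4e^2k^2p^2$, and the Bateman--Horn conjecture for monic quadratics
when $q>2^{10}3^2e^2p^4$. Recently Gou, Wang and Xu \cite{GWX} obtained
the twin prime asymptotic for all odd $q>10^{200}$. Without restriction
on $q$, two-point correlations were treated, with logarithmic averaging,
by Klurman, Mangerel and Ter\"av\"ainen \cite{KMT}.

Here we settle \eqref{chowla} in all degrees, and the Bateman--Horn
conjecture in degree two, over every finite field of characteristic 2.
From now on $q$ is an arbitrary power of 2.

\begin{thm}\label{main thm}
For all $k,C\ge1$ there is $\delta=\delta(q,k,C)>0$ with the following
property. If $F\in A[X]$ is separable of degree $k$, and its coefficients
have degree at most $Cn$, then
\begin{equation}
 \sum_{f\in A_n}\mu(F(f))\ll_{q,k,C} q^{(1-\delta)n}.
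\end{equation}
\end{thm}

Since $F(X)$ may be replaced by $F(f_0+MX)$, the theorem also covers sums
over $M_n$, and sums over any short interval or arithmetic progression
consisting of at least $q^{\epsilon n}$ polynomials of degree $n$.

\begin{thm}\label{BH thm}
There is $\delta=\delta(q)>0$ such that for every irreducible
$F=aX^2+bX+c\in A[X]$ with $ab\ne0$,
\begin{equation}
 \#\{f\in M_n: F(f)\text{ is irreducible}\}
 =\fs(F)\frac{q^n}{2n+\deg a}+O_F\big(q^{(1-\delta)n}\big).
\end{equation}
\end{thm}

The condition $b\neq0$ says that $F$ is separable, and $\fs(F)>0$ unless
some prime divides all values of $F$. For example, the theorem counts the
primes $f^2+Tf+1$ in $\FF_2[T]$, an analogue of Landau's problem on the
primes $n^2+1$. Our exponents $\delta$ are very small, unlike those
of \cite{SS2}, and our method does not apply in odd characteristic.

As in \cite{SS1,SS2}, we sum over sets of polynomials with a common
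derivative. In characteristic 2 this leads to very short sums of
Kloosterman type. The cohomological bounds for short sums in
\cite{SS2,SS3} lose a factor exponential in the degree of the modulus,
which is why they need $q$ to be large. We use linear algebra instead.
The size of a level set of the phase is the dimension of its ring of
functions, and we show that this ring is spanned by little more than half
as many functions as there are terms in the sum. This way of counting is
due to Smolensky \cite{Smolensky}; closely related work is described in
Section~\ref{sec:short}.

We write $\Fb$ for an algebraic closure of $\fq$, and $\Tr$ for the trace
from a finite field to $\FF_2$. We put $\psi(c)=(-1)^{\Tr c}$ for
$c\in\fq$. For $\alpha\in\fq((1/T))$ we let $e(\alpha)$ be the value of
$\psi$ at the coefficient of $T^{-1}$ in $\alpha$. The degree of a set of
primes, or of places, is the sum of the degrees of its elements.

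\section{The M\"obius function in characteristic 2}

In characteristic 2, the parity of the number of prime factors is detected
by Berlekamp's discriminant \cite{Berlekamp}, or equivalently by the
ordinary discriminant of a lift to characteristic 0, taken modulo 8; see
\cite{Swan} and \cite[\S2]{Carmon}. We shall need to split this invariant
into local terms.

\subsection{A character of the 2-adic units}
Let $W=W(\fq)$ and $\overline W=W(\Fb)$ be the rings of Witt vectors. Let
$\KK$ be the fraction field of $\overline W$, and let $v$ be the valuation
on its algebraic closure $\overline\KK$ with $v(2)=1$. For a unit
$u\in\overline W$ with Witt coordinates $(u_0,u_1,u_2,\dots)$, set
\[
 \theta_1(u)=u_1/u_0^2,\qquad \theta_2(u)=u_2/u_0^4 .
\]
These depend only on $u$ modulo 8, and do not change when $u$ is
multiplied by a Teichm\"uller representative. Witt vectors of length three
satisfy
\[
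 (1,a,b)(1,a',b')=\big(1,\;a+a',\;b+b'+aa'+(aa')^2\big),
\]
and hence, by induction,
\[
 \theta_2\Big(\prod_i u^{(i)}\Big)=\sum_i\theta_2(u^{(i)})+\eta+\eta^2,
 \qquad \eta=\sum_{i<j}\theta_1(u^{(i)})\theta_1(u^{(j)}).
\]
If $\eta\in\fq$ then $\psi(\eta+\eta^2)=1$. Therefore
$\chi=\psi\circ\theta_2$ is a character $W^\times\to\{\pm1\}$. More
generally, if a finite family of units $u^{(i)}\in\overline W$ is permuted
by the Frobenius automorphism over $W$, then
\begin{equation}\label{chi product}
 \chi\Big(\prod_iu^{(i)}\Big)=\psi\Big(\sum_i\theta_2(u^{(i)})\Big).
\end{equation}
Note also that $\chi(1+4w)=\psi(w\bmod 2)$.

Let $G\in A$ be squarefree of degree $N\geq 1$, and let $\tilde G\in W[T]$
be a lift of the same degree. By the theorem of Stickelberger and Swan
\cite{Swan}, the unit $\disc\tilde G$ is a square in $W$ if and only if
$\mu(G)=(-1)^N$. Its square root generates an unramified extension, so it
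lies in $(W^\times)^2(1+4W)$. On this group the kernel of $\chi$ is
$(W^\times)^2$. Thus
\begin{equation}\label{swan}
 \mu(G)=(-1)^N\chi(\disc\tilde G).
\end{equation}

\subsection{Factoring the discriminant}\label{sec:factor}
Let $\Phi=\sum_{j=0}^k a_j(T)Y^j\in A[Y]$ have degree $k\geq1$. Let
$l\ge1$, and assume that
\begin{equation}\label{dominant}
 N:=\deg a_0>\deg a_j+jl\qquad(1\le j\le k).
\end{equation}
Lift $\Phi$ to $\tilde\Phi\in W[T,Y]$ using Teichm\"uller representatives,
and denote partial derivatives by subscripts. If $y$ is a polynomial in
$T$ of degree at most $l$, then $\tilde\Phi(T,y)$ has degree $N$, and its
leading coefficient is a unit independent of $y$. Put
\[
 \RR(y)=\prod_{\tilde\Phi(\gamma,y(\gamma))=0}
 \tilde\Phi_T(\gamma,y(\gamma)),
\]
the roots $\gamma$ being counted with multiplicity. Up to a constant unit
this is a Sylvester determinant of size $2N-1$. It is therefore a
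polynomial over $W$, of degree at most $2kN$, in the coefficients of $y$.

Suppose that $y=u^8$, where $u\in W[T]$ lifts $s\in A$. Then
$y'\equiv0\pmod 8$, so $\disc\tilde\Phi(T,y)$ is congruent modulo 8 to a
constant unit times $\RR(y)$. By \eqref{swan},
\begin{equation}\label{mu R}
 \mu(\Phi(T,s^8))=
 \begin{cases}
  \pm\chi(\RR(u^8))&\text{if $\RR(u^8)$ is a unit},\\
  0&\text{otherwise},
 \end{cases}
\end{equation}
with a sign independent of $s$. The next lemma is a form of the resultant
formula of \cite[\S4]{CCG}.

\begin{lem}\label{factor lem}
Suppose that $\RR\neq0$. Then the set $Z$ of common zeros
$x=(\beta_x,\tau_x)\in\overline\KK{}^2$ of $\tilde\Phi$ and $\tilde\Phi_T$
is finite, and
\[
 \RR(y)=\mathrm{const}\cdot\prod_{x\in Z}
 \big(\tau_x-y(\beta_x)\big)^{\iota_x}
\]
with integers $\iota_x\ge1$. If $\tilde\Phi_Y(x)\ne0$, then $\iota_x$ is
the order of vanishing of $\tilde\Phi_T$ at $x$ on the curve
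$\tilde\Phi=0$.
\end{lem}
\begin{proof}
The zero set of $\RR$ is the union of the distinct hyperplanes
$y(\beta_x)=\tau_x$, which gives the first statement. Suppose that
$\tilde\Phi_Y(x)\ne0$. Choose $y$ on the hyperplane of $x$ and on no
other, with $y'(\beta_x)\ne0$. Then $\beta_x$ is a simple root of
$\tilde\Phi(T,y)$. It deforms to a root $\gamma(t)$ of
$\tilde\Phi(T,y+t)$ with $\gamma'(0)\ne0$, so $t$ is a local parameter on
the curve at $x$. The factor belonging to $\gamma(t)$ is the only factor
in the definition of $\RR(y+t)$ that vanishes at $t=0$, and the second
statement follows.
\end{proof}

\subsection{Good primes}
We shall compute the factors of $\RR$ only in the simplest situation.

\begin{defn}
An element $\beta\in\Fb$ is \emph{good} for $\Phi$ if $\Phi(\beta,Y)$ has
$k$ distinct roots, exactly one of the $k$ roots
$\phi=\sum\phi_i(T-\beta)^i\in\Fb[[T-\beta]]$ of $\Phi$ has $\phi_1=0$,
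and this root has $\phi_2\phi_3\ne0$. A prime is good if its roots are
good.
\end{defn}

By uniqueness, the coefficients of this root $\phi$ lie in $\fq(\beta)$.
The following lemma is proved in Section~\ref{sec:computation}.

\begin{lem}\label{local lem}
Let $\RR\ne0$, let $\beta$ be good, and put $W'=W(\fq(\beta))$. The points
$x\in Z$ for which $\beta_x$ reduces to $\beta$ are integral, reduce to
$(\beta,\phi_0)$, and satisfy $\sum\iota_x=2$. If $u\in W[T]$ lifts $s$
and $\phi_0+s(\beta)^8\neq0$, then the product of
$(\tau_x-u(\beta_x)^8)^{\iota_x}$ over these points is a unit of $W'$,
congruent modulo 8 to
\[
 w^2\Big(1+4\,\frac{\phi_2^3/\phi_3^2}{\phi_0+s(\beta)^8}\Big)
\]
for some $w\in W'^\times$.
\end{lem}

\section{Reduction to a short sum}

For Theorem~\ref{BH thm} we need a twisted form of Theorem~\ref{main thm}.
A \emph{twist modulo $Q$}, where $0\neq Q\in A$, is a function
\[
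 \omega(f)=
 \begin{cases}
 e\big(h\,\overline{(g_0+g_1f)}/Q\big)&\text{if }\gcd(g_0+g_1f,Q)=1,\\
 0&\text{otherwise},
 \end{cases}
\]
where $h,g_0,g_1\in A$ and the bar denotes an inverse modulo $Q$.
Theorem~\ref{main thm} is the case $Q=1$ of the following.

\begin{thm}\label{twisted thm}
Let $F$ be as in Theorem~\ref{main thm}, and let $\omega$ be a twist
modulo $Q$, with $\deg Q\le Cn$. Then, for some $\delta=\delta(q,k,C)>0$,
\[
 \sum_{f\in A_n}\mu(F(f))\,\omega(f)\ll_{q,k,C}q^{(1-\delta)n}.
\]
\end{thm}

In this section and the next, $n$ is large, and implied constants depend
only on $q,k,C$. We deduce the theorem from two propositions, proved in
Sections~\ref{sec:good} and~\ref{sec:short}. Let $\xi_1,\dots,\xi_k$ be
the roots of $F$ in a separable closure of $K$, to which $d/dT$ extends
uniquely.

\begin{prop}\label{good prop}
Let $F$ and $Q$ be as in Theorem~\ref{twisted thm}, and suppose that
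$\xi_1',\dots,\xi_k'$ are distinct. There is $\delta=\delta(q,k,C)>0$ such
that for all but $O(q^{(1-\delta)n})$ elements $r\in A_n$, the polynomial
$\Phi=F(r+Y)$ satisfies \eqref{dominant} with $l=\lfloor n/2\rfloor$, and
the set of its good primes not dividing $Q$ has degree at least $n/8$.
\end{prop}

\begin{prop}\label{short prop}
For every integer $C\ge1$ there is $\delta=\delta(q,C)>0$ with the
following property. Let $S_1,S_2$ be disjoint sets of primes with
\[
 \deg S_1\ge m/C,\qquad \deg(S_1\cup S_2)\le Cm .
\]
For $P\in S_1$ let $c_P\in(A/P)^\times$ and $D_P=X+a_P$, with
$a_P\in A/P$. For $P\in S_2$ let $D_P\in(A/P)[X]$ be non-zero of degree at
most $C$. Let $\mathcal U$ be the set of $s\in A_m$ such that
$D_P(s)\ne0$ for all $P\in S_1\cup S_2$. Suppose that
$\Pi:\mathcal U\to\FF_2$ is given by a polynomial over $\Fb$, of degree at
most $C$, in $\FF_2$-linear functions $A_m\to\Fb$ and in the functions
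$\sigma(D_P(s))^{-1}$, where $P\in S_2$ and $\sigma:A/P\to\Fb$ is any
embedding of fields. Then
\[
 \sum_{s\in\mathcal U}
 (-1)^{\Pi(s)+\sum_{P\in S_1}\Tr(c_P/(s+a_P))}
 \ll_{q,C}q^{(1-\delta)m}.
\]
\end{prop}

\subsection{Averaging over eighth powers}
We first arrange that the $\xi_i'$ are distinct. For given $i\ne j$, at
most one monic squarefree $M$ satisfies $((\xi_i-\xi_j)/M)'=0$, since the
ratio of two such polynomials is a square. Hence some $M$ of degree $O(1)$
satisfies none of these equations. We split the sum into classes $f_0$
modulo $M$ and replace $F$ by $F(f_0+MX)$, whose roots $(\xi_i-f_0)/M$
have distinct derivatives. This substitution takes twists to twists.

Put $m_0=\lfloor n/32\rfloor$. The sum in Theorem~\ref{twisted thm} equals
\begin{equation}\label{average}
 q^{-m_0}\sum_{r\in A_n}\ \sum_{s\in A_{m_0}}
 \mu(F(r+s^8))\,\omega(r+s^8).
\end{equation}
It is enough to save a power in the inner sum when $r$ satisfies the
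conclusion of Proposition~\ref{good prop}. Fix such an $r$, and apply
\S\ref{sec:factor} to $\Phi=F(r+Y)$. We have $N=O(n)$ and
$\deg s^8\le l/2$. By \eqref{mu R} we may assume that $\RR\ne0$.

For $\beta\in\Fb\cup\{\infty\}$, let $Z_\beta$ be the set of $x\in Z$ for
which $\beta_x$ reduces to $\beta$. For finite $\beta$ put
\[
 \kappa_\beta=\operatorname{ord}_\beta Q+\sum_{x\in Z_\beta}\iota_x .
\]
This depends only on the prime $P$ with root $\beta$, so we also denote it
by $\kappa_P$. Since $\sum_\beta\kappa_\beta=O(n)$, we can choose an
integer $\kappa\ge2$, depending only on $k$ and $C$, such that
\[
 E=\prod_{\kappa_P>\kappa}P^{\lceil\kappa_P/\kappa\rceil}
\]
has degree at most $n/100$. We split the inner sum of \eqref{average} into
classes modulo $E$, and discard the classes in which all terms vanish.
Each remaining class has the form
\[
 s=s_0+Es_1,\qquad s_1\in A_m,\qquad m=m_0-\deg E\ge n/50,
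\]
where the term at $s_0$ is non-zero. We shall show that the sum over $s_1$
is, up to sign, of the kind considered in Proposition~\ref{short prop}.

\subsection{The local factors}
Let $\tilde s_0$, $\tilde s_1$ and $\tilde P$ be the lifts with
Teichm\"uller coefficients, and define $\tilde E$ by replacing each $P$ in
$E$ by $\tilde P$. Put $y_0=\tilde s_0^8$, so that $\RR(y_0)$ is a unit.
By Lemma~\ref{factor lem}, for $\deg\Delta\le l$,
\[
 \frac{\RR(y_0+\Delta)}{\RR(y_0)}=\prod_{\beta}U_\beta,\qquad
 U_\beta=\prod_{x\in Z_\beta}\big(1+b_x\Delta(\beta_x)\big)^{\iota_x},
\]
where $b_x=1/(y_0(\beta_x)-\tau_x)$. As a polynomial in the coefficients
of $\Delta$, the left side is integral. Each linear factor on the right
has constant term 1, so by Gauss's lemma it is integral too:
\begin{equation}\label{gauss}
 v(b_x\beta_x^i)\ge0\qquad(0\le i\le l).
\end{equation}
The set $Z_\beta$ is stable under Galois conjugation over $\KK$. Hence
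$U_\beta$ has coefficients in $\overline W$, and for $x\in Z_\beta$ the
degree of $\beta_x$ over $\KK$ is at most $\#Z_\beta$. Frobenius takes
$U_\beta$ to $U_{\beta^q}$. We now substitute
\[
 \Delta=(\tilde s_0+\tilde E\tilde s_1)^8-\tilde s_0^8,
\]
which is divisible by $\tilde E$, and regard $U_\beta$ as a polynomial in
the coefficients of $\tilde s_1$.

\begin{lem}\label{bounded lem}
Modulo 8, each $U_\beta$ has degree $O(1)$. Modulo 2 we have
$U_\infty=1$, and for a root $\beta$ of $P$ the reduction of $U_\beta$ is
the value at $\beta$ of $D_P^0(s_1)$, where $D_P^0\in(A/P)[X]$ is non-zero
of degree $O(1)$.
\end{lem}
\begin{proof}
If $\kappa_\beta\le\kappa$, then $U_\beta$ is a product of at most
$\kappa$ factors of degree at most 8, and
$\Delta\equiv(Es_1)^8\pmod 2$. Both claims follow, the coefficients of
$D_P^0$ lying in $A/P$ by Galois invariance.

If $\kappa_\beta>\kappa$ and $x\in Z_\beta$, then $v(\tilde P(\beta_x))$
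is positive, hence at least $1/\kappa_\beta$. Therefore
$v(b_x\tilde E(\beta_x))\ge1/\kappa$. If $x\in Z_\infty$, then likewise
$v(1/\beta_x)\ge1/(2kN)$, and \eqref{gauss} with $i=l$ gives
$v(b_x\beta_x^i)\ge l/(4kN)$ for $i\le l/2$. So in both cases all the
coefficients of $b_x\Delta(\beta_x)$ have valuation bounded below by a
positive constant. It follows that $U_\beta\equiv1\pmod2$, and that a
product of more than $O(1)$ of the terms $b_x\Delta(\beta_x)$ vanishes
modulo~8.
\end{proof}

When a polynomial of degree $d$ is evaluated at Teichm\"uller
representatives, its $i$-th Witt coordinate is a polynomial of degree at
most $2^id$ in their reductions. Thus $\theta_2(U_\beta)$ is a polynomial
of degree $O(1)$ in the coefficients of $s_1$, divided by the fourth power
of $U_\beta\bmod2$.

Let $S_1$ be the set of good primes not dividing $Q$, and let $S_2$ be the
set of all other primes with $\kappa_P>0$. A prime $P\in S_1$ has
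$\kappa_P=2$, so it does not divide $E$. Identify $A/P$ with $\fq(\beta)$
for a root $\beta$ of $P$. By Lemma~\ref{local lem} and \eqref{gauss}, the
$b_x$ with $x\in Z_\beta$ are units, and $U_\beta$ is a unit exactly when
$\phi_0+s^8\ne0$ in $A/P$. In that case, taking norms in
Lemma~\ref{local lem} gives
\begin{equation}\label{good factor}
 \chi\Big(\prod_{P(\beta)=0}U_\beta\Big)
 =\pm(-1)^{\Tr\left(\phi_2^3\phi_3^{-2}/(\phi_0+s^8)\right)}
 =\pm(-1)^{\Tr(c_P/(s_1+a_P))},
\end{equation}
where the sign, $a_P$ and $c_P\ne0$ do not depend on $s_1$. For the second
equality we took eighth roots in $A/P$, which preserves the trace, and
divided by $E$.

\subsection{The twist}
Write $g=g_0+g_1(r+s^8)=g^*+g_1(Es_1)^8$. Here $g^*$ is prime to $Q$, by
the choice of $s_0$. When $g$ is prime to $Q$,
\[
 \omega(r+s^8)=\psi\Big(\sum_{Q(\beta)=0}\res_\beta\frac{h\,dT}{gQ}\Big).
\]
The Taylor coefficients of $g$ at $\beta$ are $\FF_2$-affine functions of
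$s_1$. If $\kappa_\beta\le\kappa$, the residue at $\beta$ is a polynomial
of degree $O(1)$ in these coefficients and $1/g(\beta)$. If
$\kappa_\beta>\kappa$, then $(g-g^*)^\kappa/Q$ is regular at $\beta$.
Expanding $1/g$ in powers of $g-g^*$, we see that the residue is then a
polynomial of degree less than $\kappa$ in the Taylor coefficients.

For $P\in S_2$ put $D_P=D_P^0\cdot(g^*+g_1E^8X^8)$ if $P\mid Q$, and
$D_P=D^0_P$ otherwise. The term at $s_1$ is non-zero exactly when $s_1$
lies in the set $\mathcal U$ of Proposition~\ref{short prop}. By
\eqref{mu R}, \eqref{chi product} and \eqref{good factor}, it then has the
form required there, up to a constant sign, with
\[
 \Pi=\Tr\Big({\sum_\beta}'\theta_2(U_\beta)
 +\sum_{Q(\beta)=0}\res_\beta\frac{h\,dT}{gQ}\Big).
\]
Here $\sum'$ runs over $\infty$ and the roots of the primes in $S_2$. The
class of polynomial expressions allowed in Proposition~\ref{short prop} is
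preserved by squaring, with no increase in degree, so taking the trace
does no harm. Finally $\deg S_1\ge n/8$ and $\deg(S_1\cup S_2)=O(n)$. The
proposition therefore applies, and Theorem~\ref{twisted thm} follows.

\section{Existence of good primes}\label{sec:good}

In this section we prove Proposition~\ref{good prop}. We say that a
property holds for \emph{almost all} elements of a set if the proportion
of exceptions is $O(q^{-\delta n})$ for some $\delta=\delta(q,k,C)>0$.

\subsection{The degree condition}
Extend the degree, which is minus a valuation, to the splitting field of
$F$. For each $i$, at most $q^{l+1}$ polynomials $r$ satisfy
$\deg(r-\xi_i)\le l$. So for almost all $r$ we have $\deg(r-\xi_i)>l$ for
every $i$. Since $a_j/a_0$ is the $j$-th elementary symmetric function of
the $1/(r-\xi_i)$, this implies \eqref{dominant}.

\subsection{Zeros in a prescribed set}
Let $\xi=\xi_1$ and $L=K(\xi)$. Degrees of places and divisors of $L$ are
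taken relative to $\fq$, and zeros are counted with degree and
multiplicity.

\begin{lem}\label{zeros lem}
Let $\eta\in L$, let $j\in\{2,4\}$, let $n'\ge n/5$, and let $\Sigma$ be a
set of finite places of $L$ of degree $O(n)$. Then for almost all
$u\in A_{n'}$, the function $\eta+u^j$ is non-zero and has at most $n/32$
zeros in $\Sigma$.
\end{lem}
\begin{proof}
At most one $u$ makes the function zero. If there are more than $n/32$
zeros in $\Sigma$, then $\eta+u^j$ vanishes on an effective divisor
$\mathfrak d$ supported on $\Sigma$, with $n/32<\deg\mathfrak d=O(n)$. As
$L$ has at most $kq^d$ finite places of degree $d$, we have
$\#\Sigma=O(n/\log n)$. Hence there are at most
$\binom{O(n)}{\#\Sigma}=q^{o(n)}$ such divisors. The polynomials whose
$j$-th power vanishes on $\mathfrak d$ form an ideal of $A$, whose
generator has degree at least $\deg\mathfrak d/(4k)$. The elements $u$
giving rise to $\mathfrak d$ lie in one class modulo this ideal, so their
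proportion is at most $q^{-n/(128k)}$.
\end{proof}

\subsection{Counting good points}
Let $Q_1$ be the product of $Q$, the leading coefficient of $F$, the
discriminant of $F$, and the numerator of
$\prod_{i<j}(\xi_i'-\xi_j')^2\in K^\times$. It is non-zero of degree
$O(n)$. If $Q_1(\beta)\ne0$, then $F(r+Y)$ has $k$ roots in
$\Fb[[T-\beta]]$, with distinct constant terms and distinct linear terms.

Since $L/K$ is separable, $1,T,T^2,T^3$ is a basis of $L$ over $L^4$.
Write
\[
 \xi=\sum_{i=0}^3T^i\eta_i^4,\qquad r=\sum_{i=0}^3T^ir_i^4,\qquad
 z_i=\eta_i+r_i .
\]
As $r$ ranges over $A_n$, the $r_i$ range independently over sets
$A_{n_i}$ with $n_i\ge n/4-1$. The first three Hasse derivatives of the
root $\phi=\xi+r$ of $\Phi$ are
\[
 \phi^{[1]}=B^2,\qquad \phi^{[2]}=z_2^4+Tz_3^4,\qquad \phi^{[3]}=z_3^4,
 \qquad\text{where } B=z_1^2+Tz_3^2 .
\]
By implicit differentiation, they are rational functions of degree $O(1)$
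in $\xi$ and $O(n)$ in $T$. So each of them, if non-zero, has $O(n)$
zeros.

We choose $r_3$, $r_1$ and $r_2$ in this order. For all but at most one
$r_3$ we have $z_3\neq0$. Let $\Sigma_1$ be the set of finite places at
which $Q_1$ or $z_3$ vanishes. By Lemma~\ref{zeros lem}, for almost all
$r_1$ the function $B$ has at most $n/32$ zeros in $\Sigma_1$. Moreover,
for almost all $r_1$ it has, at each infinite place, a pole of order at
least $n/4$ times that of $T$. Indeed, two values of $r_1$ for which this
fails at the same place differ by a polynomial of degree less than $n/8$.
Then $B$ has at least $n/4$ zeros, all of them finite. Those outside
$\Sigma_1$ are simple, because $dB/dT=z_3^2$. By Lemma~\ref{zeros lem}
again, for almost all $r_2$ the function $\phi^{[2]}$ has at most $n/32$
zeros among the zeros of $B$.

This leaves at least $n/4-n/16$ geometric points of the curve at which
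$\phi^{[1]}=0$ and $Q_1\phi^{[2]}\phi^{[3]}\ne0$. By the choice of $Q_1$,
their $T$-coordinates are distinct, are good for $\Phi$, and are not roots
of $Q$. This proves Proposition~\ref{good prop}.

\section{Bounding the short sum}\label{sec:short}

In this section ``linear'' and ``affine'' refer to the structure over
$\FF_2$, and we use the convention $0^{-1}=0$.

\begin{prop}\label{level prop}
For every integer $C\ge1$ there is $\delta>0$ such that the following
holds for all large $n$. Let $V$ be a finite vector space over $\FF_2$.
Let $x_j:V\to\FF_{2^{d_j}}\subset\Fb$, for $1\le j\le t$, be affine maps,
and put $\ell_{j,i}=x_j^{2^i}$ for $i\in\Z/d_j$. Let
$J\subset\{1,\dots,t\}$. Assume that
\[
 t\le\delta n,\qquad \sum_{j}d_j\le Cn,\qquad \sum_{j\in J}d_j\ge n/C,
\]
and that the linear parts of any $n$ or fewer of the $\ell_{j,i}$ are
linearly independent over $\Fb$. Let
\[
 g=\sum_{j\in J}\Tr(c_jx_j^{-1})+\Pi,\qquad c_j\in\FF_{2^{d_j}}^\times,
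\]
where $\Pi$ is a polynomial over $\Fb$ of degree at most $C$ in affine
functions $V\to\Fb$ and in the $\ell_{j,i}^{-1}$ with $j\notin J$. Then
every level set of $g$ has at most $(\frac12+2^{-\delta n})\#V$ elements.
\end{prop}

The proof is a dimension count in the manner of \cite{Smolensky}. Kopparty
\cite{Kopparty} carried out such counts on $\FF_{2^d}$ using the binary
digits of exponents. Nawaz, Gong and Gupta \cite{NGG} used the fact that
division by $x$ has little effect on these digits unless there is a long
run of zeros. Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola
\cite{CHLLTV} obtained exponentially small errors from a dimension count
with many blocks; see \cite{More} for a formulation through the rank of a
leading operator. The additional difficulty here is that the $\ell_{j,i}$
may be far more numerous than $\dim V$, while their inverses have large
degree.

\subsection{Deduction of Proposition~\ref{short prop}}
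We may remove from $S_2$ the primes with constant $D_P$. Put
$S=S_1\cup S_2$, and note that $\#S=O(m/\log m)$. The polynomials
$1,X,X^2,X^4,\dots,X^{2^{C-1}}$ are linearly dependent modulo $D_P$, so
some non-zero combination $L_P\in(A/P)[X]$ of them is divisible by $D_P$.
For $P\in S_1$ we take $L_P=D_P$. Each $L_P$ defines an affine map on
$A/P$, whose fibers have at most $2^C$ elements.

Divide $A_m$ into cells by specifying, for each $P\in S$, either that $s$
is congruent to a given root of $L_P$, or that $L_P(s)\neq0$. There are
$2^{o(m)}$ cells, and $\mathcal U$ is a union of cells. On a cell
contained in $\mathcal U$, the function $1/D_P(s)$ is either constant or
equal to $(L_P/D_P)(s)\cdot L_P(s)^{-1}$. So on this cell $\Pi$ agrees
with a polynomial $\Pi_1$ of degree $O(1)$ in linear functions and the
$\sigma(L_P(s))^{-1}$, $P\in S_2$. Take a finite field containing all the
coefficients and values involved, and an element $\vartheta$ of it of
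trace 1. Replacing $\Pi_1$ by $\Tr(\vartheta\Pi_1)$, which is an
expression of the same kind, we make it $\FF_2$-valued everywhere.

By inclusion--exclusion, the sum over the cell is a signed combination of
$2^{o(m)}$ sums over residue classes modulo squarefree products $M$ of
primes of $S$. If $\deg M>m/(2C)$, the trivial bound suffices. Otherwise
we parametrize the class by $A_{m'}$, where $m'=m-\deg M\ge m/2$. The
primes dividing $M$ contribute constants and can be removed from $S$,
after which $\deg S_1\ge m/(2C)$. The remaining $L_P$ keep their shape
under this change of variable, and we keep the same notation.

Let $Y_P\subset A/P$ be a complement to the image of the linear part of
$L_P$, so that $\#Y_P\le2^C$. Put
\[
 V=A_{m'}\times\prod_PY_P,\qquad x_P(s,y)=L_P(s)+y_P,
\]
and extend the phase to $V$ by writing $x_P^{-1}$ for $L_P(s)^{-1}$. We
have $\#V=q^{m'}2^{o(m)}$. Detecting the condition $y=0$ by characters
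only adds linear functions to the phase. It thus remains to check the
independence hypothesis of Proposition~\ref{level prop}, with
$n=\lfloor m'/C\rfloor$. The other hypotheses hold with a larger constant
in place of $C$.

Write $q=2^\nu$. The functions $s\mapsto\sigma(s\bmod P)$ are the
functions $s(\beta)^{2^i}$, with $P(\beta)=0$ and $0\le i<\nu$. The
$2^i$-th powers of the coefficients of $s$, for $0\le i<\nu$, are
independent over $\Fb$. Hence, by the Vandermonde determinant, any $m'$ of
the functions $s(\beta)^{2^i}$ are independent. Consider a relation among
the linear parts of at most $n$ of the $\sigma(x_P)$. At $y=0$ it involves
at most $Cn\le m'$ of these functions, so the part belonging to each $P$
vanishes there. That part also vanishes on $Y_P$, on which the other parts
are zero, and so it vanishes on $V$. Since $x_P$ is surjective and the
embeddings $\sigma$ are independent, the relation is trivial.
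Proposition~\ref{level prop}, applied to both level sets, now gives
Proposition~\ref{short prop}.

The rest of this section is the proof of Proposition~\ref{level prop}.

\subsection{Words and blocks}
Choose a complement in $V$ to the common kernel of the linear parts of the
$x_j$. By treating each of its cosets separately, we may assume that
$(x_j)_j$ is injective. Every affine function $V\to\Fb$ is then an
$\Fb$-linear combination of 1 and the $\ell_{j,i}$. Put $m=\dim V$.

Let $\Omega$ be the set of indices $p=(j,i)$, regarded as a disjoint union
of oriented cycles $\Z/d_j$. We choose a subset $\Omega_1$ as follows. If
some $j\in J$ has $d_j\ge n/(4C)$, we let $\Omega_1$ be an arc of length
$\lfloor n/(8C)\rfloor$ in that cycle. Otherwise we let $\Omega_1$ be a
union of cycles indexed by elements of $J$, of total length between
$n/(4C)$ and $n/(2C)$. In both cases
\[
 n/(9C)\le n_1:=\#\Omega_1\le n/2 .
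\]
Fix an integer $h$ with $(h+1)^{2C/h}\le2^{1/4}$, put $H=Ch+2$, and assume
that $\delta\le1/(36CH)$. Cut $\Omega_1$ into \emph{inner blocks} of $H$
consecutive positions, and its complement into \emph{outer blocks} of $h$
consecutive positions, allowing one shorter block in each cycle or arc.
There are at most $Cn/h+t\le2Cn/h$ outer blocks.

A \emph{word} is an element $w\in\{0,1\}^\Omega$, and we write
$\ell^w=\prod_p\ell_p^{w_p}$. Since $\ell_p^2=\ell_{p+1}$, these monomials
span all functions $V\to\Fb$. A zero of $w$ is called a \emph{gap} if it
is preceded by a one somewhere in its block, and a \emph{leading zero}
otherwise. Let $z(w)$ be the number of gaps.

\begin{lem}\label{mult lem}
We have $\ell_p\ell^w=\ell^{w'}$ for a word $w'$ with $z(w')\ge z(w)-1$.
In case of equality, one of the following holds:
\begin{enumerate}
\item[(a)] $p$ is a gap of $w$, and $w'$ is obtained by putting a one
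at $p$;
\item[(b)] $p\in\Omega_1$, and $w'$ agrees with $w$ outside $\Omega_1$;
\item[(c)] $w'$ has more leading zeros outside $\Omega_1$ than $w$.
\end{enumerate}
\end{lem}
\begin{proof}
If the cycle of $p$ is filled with ones, it contains no gaps, and
$z(w')\ge z(w)$. Otherwise let $p'$ be the first zero at or after $p$.
Then $w'$ is obtained by erasing the ones at $p,\dots,p'-1$ and putting a
one at $p'$. Every gap of $w$ other than $p'$ is a gap of $w'$: if a one
preceding it in its block is erased, then $p'$ lies between the two. So
$z(w')\ge z(w)-1$, and equality requires that $p'$ is a gap of $w$ and
that no new gap appears. If $p'=p$ we obtain (a). If not, the erased
positions are leading zeros of $w'$, and $p'$ is in the block of $p'-1$.
Hence each block that changes gains leading zeros, and (b) or (c) holds.
\end{proof}

We write $\mathbf 0$ and $\mathbf 1$ for blocks filled with zeros and with
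ones, and $\mathbf u$ for a block of length $H$ reading $10\cdots0$. A
\emph{move} replaces a string of two or more distinct consecutive blocks
according to the rule
\begin{equation}\label{move}
 (\mathbf u,\mathbf 0,\dots,\mathbf 0,\mathbf u)\longmapsto
 (\mathbf 1,\mathbf 1,\dots,\mathbf 1,\mathbf 0).
\end{equation}
We say that the move starts at the second position of its first block.

\begin{lem}\label{div lem}
We have $\ell_p^{-1}\ell^w=\ell^{w'}$ for a word $w'$ with
$z(w')\ge z(w)-(2H-2)$. Equality holds if and only if $w$ admits a move
starting at $p$, and then $w'$ is the result of that move. If the cycle of
$p$ does not meet $\Omega_1$, then $z(w')\ge z(w)-2h$.
\end{lem}
\begin{proof}
A block of length $L$ has at most $L-1$ gaps, with equality for $L>1$ only
if it reads $10\cdots0$. Only the cycle of $p$ changes. If it has no one
outside $p$, then at most one of its blocks has gaps, and the claims are
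clear. Otherwise let $p'$ be the first one at or after $p$. Then $w'$ is
obtained by putting ones at $p,\dots,p'-1$ and a zero at $p'$. This
identity holds also where $\ell_p=0$, as both sides vanish there. Only the
blocks of $p$ and $p'$ can lose gaps, which gives both inequalities. A
loss of $2H-2$ gaps means that these blocks are distinct, read $\mathbf u$
in $w$, and have no gaps in $w'$. This is the case exactly for the move
\eqref{move} starting at $p$.
\end{proof}

\subsection{The leading operator}
For $p=(j,i)$ with $j\in J$ put $c_p=c_j^{2^i}$, so that
$g=\sum_pc_p\ell_p^{-1}+\Pi$. Let $\mathcal W$ be the $\Fb$-vector space
with basis $\{0,1\}^{\Omega_1}$. Define $\Theta:\mathcal W\to\mathcal W$
by $\Theta w=\sum c_pw'$. The sum is over the moves $w\mapsto w'$ all of
whose blocks are inner, and $p$ is the position at which the move starts.

\begin{lem}\label{rank lem}
We have $\dim\coker\Theta\le2^{n_1-1}\big(1+(1-2\cdot4^{-H})^{n/(36CH)}\big)$.
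\end{lem}
\begin{proof}
Choose $r\ge n_1/(2H)-t\ge n/(36CH)$ disjoint pairs of consecutive blocks
of length $H$. Give a pair the score 2 if it reads
$(\mathbf 1,\mathbf 0)$, the score 1 if it reads $(\mathbf 0,\mathbf u)$,
and the score 0 otherwise. The score of a word is the sum over the pairs.

The move $(\mathbf u,\mathbf u)\mapsto(\mathbf 1,\mathbf 0)$ on one of the
chosen pairs raises the score by 2. Any other move raises it by at most 1.
Indeed, a pair that is changed but does not contain the last block of the
move ends with second block $\mathbf 1$, and so has score 0. If the last
block of the move is the first block of a pair, that pair ends with score
at most 1. If it is the second block of a pair, that pair changes from
$(\mathbf 0,\mathbf u)$ to $(\mathbf 1,\mathbf 0)$.

Let $\Theta_0$ be the part of $\Theta$ that raises the score by 2. The
component of highest score of any vector in $\ker\Theta$ lies in
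$\ker\Theta_0$. Hence $\dim\ker\Theta\le\dim\ker\Theta_0$, and the same
holds for the cokernels. Now $\mathcal W$ is a tensor product with one
factor of dimension $4^H$ for each pair, and one more factor for the
remaining positions. The operator $\Theta_0$ is a sum of $r$ operators,
one on the factor of each pair, where it has rank one and square zero. As
the characteristic is 2, we have $\Theta_0^2=0$. By the K\"unneth formula
its homology has dimension $2^{n_1}(1-2\cdot4^{-H})^r$. The dimension of
$\coker\Theta_0$ is the average of this number and $2^{n_1}$.
\end{proof}

\subsection{Counting dimensions}
Let $X=\{g=c\}\subset V$ be a level set, and let $R$ be the ring of
functions $X\to\Fb$. It has dimension $\#X$ and is spanned by the
$\ell^w$.

The \emph{type} $\lambda$ of a word is the list of the numbers of leading
zeros in its outer blocks. Let $\Gamma_\lambda$ consist of the positions
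of these leading zeros, together with the position of the first one in
each non-zero outer block. A word has type $\lambda$ if and only if it
takes prescribed values on $\Gamma_\lambda$. Therefore
\begin{equation}\label{kraft}
 \sum_\lambda2^{-\#\Gamma_\lambda}=1,\qquad
 \#\{\text{types}\}\le(h+1)^{2Cn/h}\le2^{n/4}.
\end{equation}

Order the types totally, so that those with more leading zeros in all come
first. For $a\in\Z$, let $R_{a,\lambda}$ be the span of the $\ell^w$ such
that either $z(w)>a$, or $z(w)=a$ and the type of $w$ is at most
$\lambda$. Define $R^-_{a,\lambda}$ in the same way, with type strictly
less than $\lambda$. These spaces form a filtration of $R$, so
\begin{equation}\label{graded}
 \#X=\sum_\lambda\dim G_\lambda,\qquad
 G_\lambda=\bigoplus_aR_{a,\lambda}/R^-_{a,\lambda}.
\end{equation}
A word $w$ of type $\lambda$ has a class $[w]$ in the summand $a=z(w)$,
and these classes span $G_\lambda$. Let $G^0_\lambda$ be the span of those
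$[w]$ for which $w$ has no ones outside $\Omega_1\cup\Gamma_\lambda$. Such
a word is determined by its restriction to $\Omega_1$, which is arbitrary.
Thus $G_\lambda^0$ is a quotient of $\mathcal W$.

\begin{lem}\label{span lem}
We have $\dim G_\lambda\le
2^{m-\min(n,\,n_1+\#\Gamma_\lambda)}\dim G^0_\lambda$.
\end{lem}
\begin{proof}
By Lemma~\ref{mult lem}, multiplication by $\ell_p$, and hence by any
affine function $\varphi$, maps $R_{a,\lambda}$ to $R_{a-1,\lambda}$ and
$R^-_{a,\lambda}$ to $R^-_{a-1,\lambda}$. It therefore induces an operator
$[\varphi]$ on $G_\lambda$ that lowers $a$ by one. These operators commute
and depend linearly on $\varphi$, and constants induce zero. Also
$[\varphi]^2=0$, because $\varphi^2$ is again affine and so lowers $a$ by
at most one. Lemma~\ref{mult lem} shows further that $[\ell_p]=0$ for
$p\in\Gamma_\lambda$, and that $[\ell_p]$ preserves $G_\lambda^0$ for
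$p\in\Omega_1$. Every class $[w]$ is obtained from a class in
$G^0_\lambda$ by filling gaps, that is, by applying operators $[\ell_p]$.

The linear functions $V\to\Fb$ form a space of dimension $m$. By the
independence hypothesis, the linear parts of the $\ell_p$ with
$p\in\Omega_1\cup\Gamma_\lambda$ span a subspace of dimension at least
$\min(n,n_1+\#\Gamma_\lambda)$. Let $\varphi_1,\dots,\varphi_b$ be a basis
of a complement. By the above, $G_\lambda$ is the sum of the $2^b$ images
of $G_\lambda^0$ under the squarefree monomials in
$[\varphi_1],\dots,[\varphi_b]$.
\end{proof}

Call $\lambda$ \emph{exceptional} if $\Omega_1$ is an arc and all the
outer blocks of its cycle are zero in words of type $\lambda$. These
blocks have total length at least $n/(8C)$, so the exceptional types
contribute at most $2^{-n/(8C)}$ to the sum in \eqref{kraft}.

\begin{lem}\label{relation lem}
If $\lambda$ is not exceptional, then $G^0_\lambda$ is a quotient of
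$\coker\Theta$.
\end{lem}
\begin{proof}
Let $w$ be one of the words used to define $G_\lambda^0$. In $R$ we have
\[
 \sum_pc_p\ell_p^{-1}\ell^w+(\Pi-c)\ell^w=0 .
\]
The cycles indexed by $j\notin J$ do not meet $\Omega_1$. So by
Lemmas~\ref{mult lem} and~\ref{div lem}, $(\Pi-c)\ell^w$ is a combination
of monomials with at least $z(w)-2Ch$ gaps, and $2Ch<2H-2$. By
Lemma~\ref{div lem}, the relation therefore says that $\sum c_p[w']=0$,
the sum being over all moves $w\mapsto w'$, provided these moves preserve
the type. A move begins and ends with an inner block. If it contained an
outer block, then $\Omega_1$ would be an arc and all the outer blocks of
its cycle would be zero. Thus every move consists of inner blocks, and the
relation says that $\Theta(w|_{\Omega_1})$ maps to zero in $G_\lambda^0$.
\end{proof}

We now combine \eqref{kraft} and \eqref{graded} with
Lemmas~\ref{rank lem}, \ref{span lem} and~\ref{relation lem}, using
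$\dim G^0_\lambda\le2^{n_1}$ when $\lambda$ is exceptional or
$n_1+\#\Gamma_\lambda>n$. This gives
\begin{align*}
 2^{-m}\#X&\le\sum_\lambda2^{-\#\Gamma_\lambda}\,
 \frac{\dim G_\lambda^0}{2^{n_1}}+2^{n/4}\,2^{n_1-n}\\
 &\le\tfrac12+\tfrac12(1-2\cdot4^{-H})^{n/(36CH)}+2^{-n/(8C)}+2^{-n/4}.
\end{align*}
Since $H$ depends only on $C$, Proposition~\ref{level prop} follows, after
decreasing $\delta$.

\section{Prime values of quadratic polynomials}

We now prove Theorem~\ref{BH thm}. The division into three ranges follows
\cite{SS2}, and the use of binary quadratic forms goes back to Hooley
\cite{Hooley}. Implied constants may depend on $F$.

\subsection{Roots of the quadratic congruence}

\begin{prop}\label{roots prop}
There is $\delta_0=\delta_0(q)\in(0,\frac14]$ such that, for all $h\in A$
with $\deg h\le j/2$,
\[
 \sum_{d\in M_j}\mu(d)
 \sum_{\substack{\alpha\bmod d\\ d\mid F(\alpha)}}e(h\alpha/d)
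 \ll q^{(1-\delta_0)j}.
\]
\end{prop}
\begin{proof}
Consider pairs $(\mm,\vv)$, where $\mm=(m_{ik})$ is a $2\times2$ matrix
over $A$ with characteristic polynomial $X^2+bX+ac$, and $\vv=(y,x)^t$ has
coprime entries. This polynomial is irreducible over $K$, so
$m_{12}\neq0$. The matrix $\mathbf N$ with columns $\vv$ and $\mm\vv$ has
determinant
\[
 Q_\mm(x,y)=m_{12}x^2+bxy+m_{21}y^2 .
\]
Call the pair \emph{admissible} if $a\mid\mm\vv$ and
$Q_\mm(x,y)/a\in M_j$. An element $\gamma\in\SL_2(A)$ acts on admissible
pairs by $(\mm,\vv)\mapsto(\gamma\mm\gamma^{-1},\gamma\vv)$. It replaces
$\mathbf N$ by $\gamma\mathbf N$, so the action is free. Each orbit
contains a pair with $\vv=(1,0)^t$, and for such a pair
\[
 \mm=\begin{pmatrix}a\alpha&F(\alpha)/d\\ ad&a\alpha+b\end{pmatrix},
 \qquad d\in M_j,\quad d\mid F(\alpha).
\]
The stabilizer of $(1,0)^t$ changes $\alpha$ by arbitrary multiples of
$d$. Thus the orbits correspond bijectively to the terms
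$(d,\alpha\bmod d)$ of our sum. For any pair in the orbit of $(d,\alpha)$
we have $d=Q_\mm(x,y)/a$. Also $\mm\vv=\gamma(a\alpha,ad)^t$ for some
$\gamma\in\SL_2(A)$ with first column $\vv$. If $y_1$ denotes the first
entry of $\mm\vv$, and $y\neq0$, this gives
\begin{equation}\label{fraction}
 \frac\alpha d\equiv\frac{\overline x}{y}+\frac{y_1}{ady}\pmod{A},
 \qquad x\overline x\equiv1\pmod y .
\end{equation}

The rows of $\mathbf N$ span the lattice $A(1,a\alpha)+A(0,ad)$. For a
non-zero vector $(u,u_1)$ of this lattice, $u_1^2+buu_1+acu^2$ is a
non-zero multiple of $d$, so $\max(\deg u,\deg u_1)\ge j/2-O(1)$. By
lattice reduction over $A$, there is a basis of two vectors whose degrees
add up to $\deg(ad)$. Hence there is a constant $c_0$ such that each orbit
contains a pair for which all entries of $\mathbf N$ have degree at most
$j/2+c_0$. Call such a pair \emph{reduced}.

The matrix $\mathbf N^{-1}\mm\mathbf N$ is the companion matrix of
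$X^2+bX+ac$. So the matrices $\mm$ of reduced pairs have entries of degree
$O(1)$, and lie in a finite set independent of $j$. The same is true of
the elements $\gamma=\mathbf N'\mathbf N^{-1}$ that carry one reduced pair
to another. We write our sum as a sum over reduced admissible pairs, each
weighted by the reciprocal of the number of reduced pairs in its orbit.
For given $\mm$, this weight, the condition of being reduced, and the
conditions on the degree and leading coefficient of $Q_\mm(x,y)$ depend
only on the coefficients of $x$ and $y$ in degrees at least $j/2-O(1)$.

The pairs with $\deg y<j/4$ contribute $O(q^{3j/4})$. For the others, and
for large $j$, the fraction $hy_1/(ady)$ has degree at most $-2$. So
$e(h\alpha/d)=e(h\overline x/y)$ by \eqref{fraction}. Fix $\mm$, $y$, the
top coefficients of $x$, and a class of $x$ modulo $a$ for which
$a\mid\mm\vv$. Then $x=x_0+as$, where $s\in A_m$ and $m=j/2-O(1)$, and the
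only remaining condition is $\gcd(x,y)=1$. The polynomial
$Q_\mm(x_0+aX,y)/a$ lies in $A[X]$ and has degree 2. It is separable since
$by\ne0$, and its coefficients have degree at most $3m$.
Theorem~\ref{twisted thm}, with $k=2$ and $C=3$, saves a power of $q^m$ in
the sum over $s$. This proves the proposition.
\end{proof}

\subsection{The three ranges}
Let $\Lambda$ be the von Mangoldt function, and let $n$ be large, so that
$\deg F(f)=2n+\deg a$ for all $f\in M_n$. The identity
$\Lambda(G)=-\sum_{d\mid G}\mu(d)\deg d$, with $d$ monic, gives
\[
 \sum_{f\in M_n}\Lambda(F(f))=-\sum_{j\le2n+\deg a}j\,\mathcal S_j,\qquad
 \mathcal S_j=\sum_{d\in M_j}\mu(d)\,\#\{f\in M_n:d\mid F(f)\}.
\]
Put $\epsilon=\delta_0/2$.

Suppose first that $j\le n$. Then $\mathcal S_j=q^ng_j$, where
\[
 \mathcal G(u)=\sum_jg_ju^j=\prod_P\big(1-\rho(P)u^{\deg P}/|P|\big).
\]
Let $\mathcal Z$ be the zeta function of the splitting field of $F$, in
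the variable $q^{-s}$. Comparing Euler factors shows that
$\mathcal G(u)\mathcal Z(u/q)$ is holomorphic for $|u|<q^{1/2}$. By Weil's
Riemann hypothesis for curves, $\mathcal G$ is then holomorphic in this
disc, and $\mathcal G(1)=0$. Hence
\[
 -\sum_{j\le n}jg_j=-\mathcal G'(1)+O(q^{-n/4}).
\]
The sum of $(\rho(P)-1)/|P|$ over the primes of degree $i$ is
$(-1)^i/i+O(q^{-i/2})$ if the splitting field is $\FF_{q^2}(T)$, and
$O(q^{-i/2})$ otherwise. So \eqref{singular} converges. Since
$1-u=\prod_P(1-u^{\deg P}/|P|)$, Abel's theorem gives
\[
 -\mathcal G'(1)=\lim_{u\to1^-}\frac{\mathcal G(u)}{1-u}=\fs(F).
\]

Suppose next that $n<j\le(1+\epsilon)n$. For $d\in M_j$,
\[
 \#\{f\in M_n:f\equiv\alpha\bmod d\}
 =q^{n-j}\sum_{h\in A_{j-n}}e(hT^n/d)\,e(h\alpha/d).
\]
The factor $e(hT^n/d)$ does not depend on $d$, because $d$ is monic and
$\deg(hT^n)<j$. Proposition~\ref{roots prop} therefore gives
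$\mathcal S_j\ll q^{(1-\delta_0)j}\le q^{(1-\epsilon)n}$.

Finally, suppose that $j>(1+\epsilon)n$. We pass to the complementary
divisor $d_1$, which has degree $i=2n+\deg a-j\le(1-\epsilon/2)n$. Then
\[
 \mathcal S_j=\sum_{d_1\in M_i}
 \sum_{\substack{f_0\bmod d_1\\ d_1\mid F(f_0)}}\
 \sum_{s\in A_{n-i}}\mu\big(ad_1s^2+bs+F(f_0)/d_1\big),
\]
where the representatives $f_0$ are taken in $M_n$. Theorem~\ref{main thm}
applies to the inner sum, with $k=2$ and $C=6/\epsilon$. By Hensel's
lemma, $\rho(d_1)$ is at most a constant times the number of divisors of
$d_1$, which is $q^{o(n)}$. Hence $\mathcal S_j\ll q^{(1-\delta)n}$ for
some $\delta=\delta(q)>0$.

Altogether, after decreasing $\delta$,
\[
 \sum_{f\in M_n}\Lambda(F(f))=\fs(F)q^n+O(q^{(1-\delta)n}).
\]
It remains to remove the proper prime powers. Exponents greater than 2
account for $O(q^{2n/3})$ values of $f$. If $F(f)$ is a square, its
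derivative vanishes. Writing $f=f_1^2+Tf_2^2$, this means that
\[
 a'(f_1^4+T^2f_2^4)+b'f_1^2+(b+Tb')f_2^2+c'=0 .
\]
As $b\ne0$, this is a non-trivial equation in $f_1$ and $f_2$, so it has
$O(q^{n/2})$ solutions with $f\in M_n$. This proves Theorem~\ref{BH thm}.

\section{Computation of the local factor}\label{sec:computation}

It remains to prove Lemma~\ref{local lem}. Let $[\beta]\in W'$ be the
Teichm\"uller representative of $\beta$, and put $t=T-[\beta]$. By
Hensel's lemma, $\tilde\Phi$ splits over $\overline W[[t]]$ as a unit
times a product of $k$ factors $Y-\tilde\phi(t)$, whose differences are
units. By Lemma~\ref{factor lem}, the points of $Z$ under consideration
correspond to the zeros of the series $\tilde\phi'$ in the disc $v(t)>0$,
and $\iota_x$ is the order of the zero. The roots with $\phi_1\ne0$ give
no such zeros. The remaining root $\tilde\phi=\sum\tilde\phi_it^i$ lies in
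$W'[[t]]$, and $\tilde\phi'\equiv\phi_3t^2$ modulo $(2,t^4)$. By
Weierstrass preparation,
\[
 \tilde\phi'=(c_0+c_1t+\cdots)(t^2+2p_1t+2p_0),\qquad
 c_0\equiv\tilde\phi_3,\quad c_1\equiv0\pmod 2 .
\]
This proves the first statement of the lemma. Comparing the first two
coefficients, we find
\begin{equation}\label{coefficients}
 \tilde\phi_1\equiv2p_0\tilde\phi_3\pmod4,\qquad
 \tilde\phi_2\equiv p_1\tilde\phi_3\pmod2 .
\end{equation}

The product to be computed is the norm of $\tilde\phi-u^8$ from the
algebra $\mathcal B=W'[[t]]/(\tilde\phi')=W'\oplus W't$ to $W'$. In
$\mathcal B$ we have $t^2=-2p_1t-2p_0$, and hence
\[
 t^3\equiv-2p_0t,\qquad t^4\equiv0\pmod 4 .
\]
Write $\tilde\phi=v_0+v_1t$ in $\mathcal B$. Then $v_0$ lifts $\phi_0$,
and by \eqref{coefficients},
\[
 v_1\equiv\tilde\phi_1-2p_1\tilde\phi_2-2p_0\tilde\phi_3
 \equiv2p_1\tilde\phi_2\pmod4 .
\]
Similarly write $u=u_0+u_1t$ in $\mathcal B$, so that $u_0$ lifts
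$s(\beta)$. We have $u^2\equiv u_0^2\pmod2$, and so
$u^8\equiv u_0^8\pmod8$. The element $w=v_0-u_0^8$ lifts
$\phi_0+s(\beta)^8$, and is therefore a unit. Modulo 8, the required norm
is that of $w+v_1t$, namely
\[
 w^2-2p_1v_1w+2p_0v_1^2\equiv
 w^2\Big(1+\frac{4p_1^2\tilde\phi_2}{w}\Big)\pmod8 .
\]
By \eqref{coefficients}, $p_1^2\tilde\phi_2$ reduces to
$\phi_2^3/\phi_3^2$, which completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{Berlekamp} E. R. Berlekamp, \emph{An analog to the discriminant
over fields of characteristic two}, J. Algebra 38 (1976), 315--317.

\bibitem{Carmon} D. Carmon, \emph{The autocorrelation of the M\"obius
function and Chowla's conjecture for the rational function field in
characteristic 2}, Philos. Trans. Roy. Soc. A 373 (2015), 20140311.

\bibitem{CR} D. Carmon and Z. Rudnick, \emph{The autocorrelation of the
M\"obius function and Chowla's conjecture for the rational function
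field}, Q. J. Math. 65 (2014), 53--61.

\bibitem{CHLLTV} E. Chattopadhyay, P. Hatami, C. H. Lee, S. Lovett, A. Tal
and E. Viola, \emph{Exponential correlation bounds for polynomials},
arXiv:2609.28839.

\bibitem{CCG} B. Conrad, K. Conrad and R. Gross, \emph{Prime
specialization in genus 0}, Trans. Amer. Math. Soc. 360 (2008),
2867--2908.

\bibitem{Entin} A. Entin, \emph{On the Bateman--Horn conjecture for
polynomials over large finite fields}, Compos. Math. 152 (2016),
2525--2544.

\bibitem{GWX} H. Gou, V. Y. Wang and M. W. Xu, \emph{Landau's problems
through ratios of $L$-functions}, arXiv:2611.18825.

\bibitem{Hooley} C. Hooley, \emph{On the number of divisors of quadratic
polynomials}, Acta Math. 110 (1963), 97--114.

\bibitem{KMT} O. Klurman, A. P. Mangerel and J. Ter\"av\"ainen,
\emph{Correlations of multiplicative functions in function fields},
Mathematika 69 (2023), 155--231.

\bibitem{Kopparty} S. Kopparty, \emph{On the complexity of powering in
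finite fields}, Proc. 43rd ACM Symposium on Theory of Computing, 2011.

\bibitem{More} \emph{More on correlation bounds for polynomials},
preprint, arXiv:2612.35847.

\bibitem{NGG} Y. Nawaz, G. Gong and K. C. Gupta, \emph{Upper bounds on
algebraic immunity of Boolean power functions}, Fast Software Encryption,
Lecture Notes in Comput. Sci. 4047, Springer, 2006.

\bibitem{SS1} W. Sawin and M. Shusterman, \emph{On the Chowla and twin
primes conjectures over $\fq[T]$}, Ann. of Math. 196 (2022), 457--506.

\bibitem{SS2} W. Sawin and M. Shusterman, \emph{M\"obius cancellation on
polynomial sequences and the quadratic Bateman--Horn conjecture over
function fields}, Invent. Math. 229 (2022), 751--927.

\bibitem{SS3} W. Sawin and M. Shusterman, \emph{Short sums of trace
functions over function fields and their applications}, arXiv:2512.24080.

\bibitem{Smolensky} R. Smolensky, \emph{Algebraic methods in the theory of
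lower bounds for Boolean circuit complexity}, Proc. 19th ACM Symposium on
Theory of Computing, 1987, 77--82.

\bibitem{Swan} R. G. Swan, \emph{Factorization of polynomials over finite
fields}, Pacific J. Math. 12 (1962), 1099--1106.

\end{thebibliography}

\end{document}
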